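\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rema}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Irreducible boundary representations in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bader-Muchnik irreducibility conjecture for finitely supported random walks on discrete subgroups of a product of two rank one groups, under a strict entropy inequality. On irreducible lattices in $\PSL_2(\mathbb R)\times\PSL_2(\mathbb R)$ this covers every such walk whose entropy is not maximal. We also exhibit a simple random walk, on another group, for which the conjecture fails.
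\end{abstract}
\maketitle

\section{Introduction}

Suppose a countable group $\Gamma$ acts on a probability space $(B,\nu)$ and preserves null sets. When do the unitary operators
\[
\pi_\nu(\gamma)\varphi=(\varphi\circ\gamma^{-1})\Bigl(\frac{d\gamma_*\nu}{d\nu}\Bigr)^{1/2}
\]
act irreducibly on $L^2(B,\nu)$? The action has to be ergodic. If it is, the question is whether an operator commuting with $\pi_\nu(\Gamma)$ must also commute with the multiplication operators.

\subsection{Unitary representations and random walks}
Let $\mu$ be a probability measure on $\Gamma$ which is \emph{generating}: its support generates $\Gamma$ as a semigroup. Let $w_n$ be the product of $n$ independent elements of law $\mu$, let $\mu^n$ be the law of $w_n$, and let $h=h(\mu)=\lim H(\mu^n)/n$ be the asymptotic entropy. The Poisson boundary of the walk is an ergodic $\Gamma$-space. Bader and Muchnik \cite{BM} conjectured that \emph{the quasi-regular representation on the Poisson boundary is irreducible}. Bj\"orklund, Hartman and Oppelmayer \cite{BHO} found counterexamples among walks with a drift on solvable groups. The problem is therefore to decide for which groups and which walks the conjecture holds.

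\subsection{The Bader-Muchnik conjecture in rank one and in higher rank}
Irreducibility is proved in \cite{BM} for Patterson-Sullivan measures of closed negatively curved manifolds. Garncarek \cite{Gar} extended this to hyperbolic groups, and deduced that \emph{the conjecture holds for symmetric finitely supported walks on hyperbolic groups}; see also \cite{Bou}. Ma \cite{Ma} treated the Thurston measure for mapping class groups.

In higher rank, Cowling and Steger \cite{CS} proved that \emph{a lattice in a semisimple Lie group $G$ acts irreducibly on $L^2(G/P)$}. Boyer, Link and Pittet \cite{BLP} derived this from an ergodic theorem for normalized averages of the operators $\pi_\nu(\gamma)$; see \cite{BBP} for recent developments. These results concern the Lebesgue class on $G/P$, and their proofs use the action of $G$ on $L^2(G/P)$. The harmonic measure of a finitely supported walk is often singular \cite{KL}. In that case $G$ does not act, and there is no formula for the Radon-Nikodym cocycle. To our knowledge the conjecture had not been established for any finitely supported walk on an irreducible lattice of rank two.

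\subsection{Statement of the main result}\label{sub:statement}
For $i=1,2$ let $X_i$ be a rank one symmetric space with curvature at most $-1$, or a locally finite regular or biregular tree. Fix $o_i\in X_i$. The boundary $B_i$ of $X_i$ carries the Bourdon metric $e^{-(\xi|\eta)_i}$, where $(\cdot|\cdot)_i$ is the Gromov product at $o_i$. Let $\Gamma$ be a discrete subgroup of $\mathrm{Isom}(X_1)\times\mathrm{Isom}(X_2)$. We assume that its action on each $X_i$ is non-elementary, that is, contains two loxodromic isometries without common fixed point in $B_i$. The projections of $\Gamma$ may be dense. Put $|\gamma|_i=d(o_i,\gamma o_i)$.

Let $\mu$ be a finitely supported generating probability measure on $\Gamma$. Almost surely $|w_n|_i/n$ tends to a constant $\ell_i>0$, and $w_no_i$ tends to a point $\xi_i\in B_i$. The \emph{harmonic measure} $\nu$ is the law of $(\xi_1,\xi_2)$ on $B=B_1\times B_2$. By the ray criterion \cite{Kai}, $(B,\nu)$ is the Poisson boundary; we shall not use this fact. Let $\nu_i$ be the marginals of $\nu$. The measures $\check\nu$ and $\check\nu_i$ are defined in the same way from $\check\mu(\gamma)=\mu(\gamma^{-1})$. Let $\delta_i$ be the largest number such that, both for $\sigma=\nu_i$ and for $\sigma=\check\nu_i$,
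\[
\liminf_{r\to0}\frac{\log\sigma(\mathrm{Ball}(\eta,r))}{\log r}\ge\delta_i\quad\text{for $\sigma$-almost every }\eta .
\]

\begin{theo}\label{theo:main}(Irreducibility for harmonic measures in rank two.)
Assume that
\begin{equation}\label{eq:gap}
h<\delta_1\ell_1+\delta_2\ell_2 .
\end{equation}
Then $\pi_\nu$ is irreducible. Moreover, if $\nu'$ is any quasi-invariant probability measure on $B$, then $\pi_\nu$ is contained in $\pi_{\nu'}$ if and only if $\nu\ll\nu'$.
\end{theo}

The measure $\mu$ need not be symmetric. Inequality \eqref{eq:gap} expresses that the two coordinates of the walk share information at a positive rate.

\subsection{Consequences and a counterexample}
For two hyperbolic planes, counting orbit points gives $h\le\ell_1+\ell_2$ for every $\mu$.

\begin{coro}\label{cor:lattice}(Irreducible lattices.)
Let $\Gamma$ be an irreducible lattice in $\PSL_2(\mathbb R)\times\PSL_2(\mathbb R)$, for instance $\PSL_2(\mathbb Z[\sqrt2])$. Let $\mu$ be finitely supported and generating, with $h\ne\ell_1+\ell_2$. Then $\pi_\nu$ is irreducible, and it is not equivalent to the representation defined by the Lebesgue measure.
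\end{coro}

Every such lattice carries simple random walks with $h\ne\ell_1+\ell_2$; see Remark \ref{rem:examples}. For some other groups \eqref{eq:gap} holds for all $\mu$.

\begin{coro}\label{cor:free}(Subgroups of a product of free groups.)
Let $F_1,F_2$ be non-abelian free groups of finite rank and let $\Gamma\subset F_1\times F_2$ be a subgroup which surjects onto both factors. Let $\mu$ be finitely supported and generating, with marginals $\mu_1,\mu_2$. If $h(\mu)<h(\mu_1)+h(\mu_2)$, then $\pi_\nu$ is irreducible. The inequality holds for every such $\mu$ when $\Gamma$ is the fibre product of $F_1$ and $F_2$ over a finitely presented non-amenable group.
\end{coro}

The walks of \cite{BHO} are not symmetric, so one might hope that the conjecture holds for all simple random walks, with no geometric hypothesis. It does not.

\begin{prop}\label{prop:lamp}(A reducible example.)
Let $F$ be free of rank $k\ge2$ and let $A$ be cyclic of finite order at least $2k$. Let $\mu$ be the uniform measure on the symmetric generating set of $A\wr F$ consisting of the elements $asa'$, where $a,a'\in A$ and $s$ is a free generator or its inverse. Then the quasi-regular representation on the Poisson boundary is reducible.
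\end{prop}

\subsection{Key points from the proofs and open cases}
Recall the two-step plan of \cite{BM} and \cite{BLP}: bound a sequence of averages of the representation uniformly, and evaluate its limit on a dense subspace, where the square root of the Poisson kernel is positive and concentrates on small sets. Lemma \ref{lem:limit} has a similar form. Our averages are quadratic in $\pi_\nu$, as in \cite{BG}, and we only need a lower bound on their limit. We play it against a Bessel inequality satisfied by the off-diagonal part of an intertwiner. This is the method of ``good vectors'' of Kuhn and Steger \cite{KS}; see also \cite{HKS}. The resulting criterion is Theorem \ref{theo:criterion}.

Two difficulties are specific to higher rank. First, the uniform bound requires shadows with bounded overlap, whereas a point of $B$ only determines a two-dimensional sector in which the walk may wander. Proposition \ref{prop:pin} shows that \eqref{eq:gap} locates the walk in this sector, by a variant of Shannon's joint typicality argument. Second, an intertwiner might move only one of the two coordinates. The same inequality excludes this (Lemma \ref{lem:strips}).

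We do not settle the conjecture for all finitely supported walks in rank two. In Corollary \ref{cor:lattice}, absolutely continuous measures are covered by \cite{CS}, so the remaining case is a singular $\nu$ with $h=\ell_1+\ell_2$. We do not know whether it occurs. Products of more than two factors, and simple groups such as $\mathrm{SL}_3(\mathbb R)$, are not treated.

\section{Irreducibility of quasi-regular representations on products}

\subsection{A criterion}
In this section $B_1,B_2$ are compact metric spaces on which a countable group $\Gamma$ acts by homeomorphisms, and $\nu$ is an ergodic quasi-invariant probability measure on $B=B_1\times B_2$ with marginals $\nu_i$. We write $\pi=\pi_\nu$. Multiplication by the characteristic function $\one_W$ is denoted $m(W)$, whatever the measure, and $\one=\one_B$.

Let $\kappa:\Gamma\to\,]0,1]$ satisfy $\nu\ge\kappa(\gamma)\gamma_*\nu$ for all $\gamma$. Then
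\begin{equation}\label{eq:kappa}
\kappa(\gamma)(\pi(\gamma)\one)^2\le1,\qquad \pi(\gamma^{-1})\one\ge\kappa(\gamma)^{1/2}.
\end{equation}
We put $\kappa(S)=\sum_{s\in S}\kappa(s)$.

Let $D_i^+,D_i^-$ be disjoint open subsets of $B_i$. Define
\[
C_i^+=B_i\setminus D_i^-,\quad C_i^-=B_i\setminus D_i^+,\quad D^\pm=D_1^\pm\times D_2^\pm,\quad C^\pm=C_1^\pm\times C_2^\pm .
\]
Thus $D^\pm\subset C^\pm$. We assume $\nu(C^+)>0$. An element $\gamma$ is \emph{aligned} if $\gamma C_i^+\subset D_i^+$, or equivalently $\gamma^{-1}C_i^-\subset D_i^-$, for $i=1,2$. A family of sets has \emph{multiplicity at most $J$} if no point lies in more than $J$ of them. If $(sC^+)_{s\in S}$ has multiplicity at most $J$, then
\begin{equation}\label{eq:mass}
\kappa(S)\,\nu(C^+)\le\sum_{s\in S}\nu(sC^+)\le J .
\end{equation}

\begin{theo}\label{theo:criterion}(Bounded overlap, divergence and thin strips imply irreducibility.)
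Assume there are a constant $J$ and finite sets $P_n$ of aligned elements such that the following conditions hold.
\begin{enumerate}
\item The families $(pC^+)_{p\in P_n}$ and $(p^{-1}C^-)_{p\in P_n}$ have multiplicity at most $J$. Moreover $\inf_n\kappa(P_n)>0$ and $\max_{p\in P_n}\diam(pC^+)\to0$.
\item For each $K>0$ there are a finite set $S\subset\Gamma$ and a non-zero $u\ge0$ in $L^2(\nu)$ such that $(s^{-1}C^-)_{s\in S}$ has multiplicity at most $J$, each $\pi(s)u$ vanishes outside $C^+$, and
\[
\sum_{s\in S}\langle\pi(s)u,\one\rangle^2\ge K\|u\|^2 .
\]
\item For $\{i,i'\}=\{1,2\}$,
\[
\lim_{n\to\infty}\ \sup_{\eta\in B_{i'}}\ \sum_{p\in P_n}\nu_i(pC_i^+)\,\one_{p^{-1}C_{i'}^-}(\eta)=0 .
\]
\end{enumerate}
Let $\nu'$ be a quasi-invariant probability measure on $B$. Then every bounded operator $T:L^2(\nu)\to L^2(\nu')$ intertwining $\pi_\nu$ and $\pi_{\nu'}$ satisfies $Tm(W)=m(W)T$ for all Borel sets $W$. In particular $\pi_\nu$ is irreducible.
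\end{theo}

We assume these hypotheses until the end of the section.

\subsection{Uniform bound and lower bound on the limit}
By \eqref{eq:kappa} and condition (1), the functions
\[
\rho_n=\sum_{p\in P_n}\kappa(p)\,(\pi(p)\one_{C^+})^2
\]
take values in $[0,J]$. They vanish outside $D^+$ and have integral $\kappa(P_n)\nu(C^+)$. Passing to a subsequence, we assume that $\rho_n$ converges weak$^*$ in $L^\infty(\nu)$ to a function $\rho\ge0$. The set $E=\{\xi\in D^+:\rho(\xi)>0\}$ has positive measure.

\begin{lemma}\label{lem:limit}(The limit of the averages.)
Let $a\ge0$ in $L^2(\nu)$ vanish outside $C^+$. Then for all $v\in L^2(\nu)$
\[
\liminf_{n\to\infty}\sum_{p\in P_n}|\langle v,\pi(p)a\rangle|^2\ge\langle a,\one\rangle^2\int_B|v|^2\rho\,d\nu .
\]
\end{lemma}
\begin{proof}
As $\pi(p)a$ vanishes outside $pC^+$,
\[
\sum_{p\in P_n}|\langle v,\pi(p)a\rangle|^2\le\|a\|^2\sum_{p\in P_n}\|m(pC^+)v\|^2\le J\|a\|^2\|v\|^2 .
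\]
Hence the square roots of both sides of the claimed inequality are Lipschitz functions of $v$, and we may assume that $v$ is continuous.

Choose $\xi_p\in pC^+$. Let $\epsilon_n$ be the largest oscillation of $v$ on a set $pC^+$ with $p\in P_n$, so that $\epsilon_n\to0$. We have
\[
|\langle v,\pi(p)a\rangle-v(\xi_p)\langle\one,\pi(p)a\rangle|^2\le\epsilon_n^2\,\nu(pC^+)\|a\|^2,
\]
and these errors add up to at most $\epsilon_n^2J\|a\|^2$. By \eqref{eq:kappa}, $\langle\one,\pi(p)a\rangle\ge\kappa(p)^{1/2}\langle a,\one\rangle$. Finally, using \eqref{eq:mass},
\[
\sum_{p\in P_n}\kappa(p)|v(\xi_p)|^2=\frac1{\nu(C^+)}\int_B|v|^2\rho_n\,d\nu+o(1).
\]
The lemma follows since $\nu(C^+)\le1$.
\end{proof}

\subsection{Supports of operators}

\begin{lemma}\label{lem:cover}
Every open set $W\subset B$ is covered, up to a null set, by the sets $\gamma E$ with $\gamma D^+\subset W$.
\end{lemma}
\begin{proof}
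Let $Z$ be the set of points which belong to sets $\gamma E$ with $\diam(\gamma D^+)$ arbitrarily small. It is $\Gamma$-invariant and contains $\limsup_n\bigcup_{p\in P_n}pE$. Since
\[
\nu\Bigl(\bigcup_{p\in P_n}pE\Bigr)\ge J^{-1}\kappa(P_n)\nu(E),
\]
the set $Z$ has positive measure. By ergodicity it is conull. As $E\subset D^+$, each point of $Z\cap W$ lies in some $\gamma E$ with $\gamma D^+\subset W$.
\end{proof}

\begin{lemma}\label{lem:borel}
Let $f:B\to Y$ be a continuous map to a metric space, and write $m_f(W)=m(f^{-1}W)$. Let $T:L^2(\nu)\to L^2(\nu')$ be bounded. If $m_f(Y\setminus W)\,T\,m_f(W)=0$ for all open $W\subset Y$, then $Tm_f(W)=m_f(W)T$ for all Borel $W\subset Y$.
\end{lemma}
\begin{proof}
A closed set $V$ is a decreasing intersection of open sets $W_k$, and $Tm_f(V)=m_f(W_k)Tm_f(V)$. Letting $k\to\infty$ gives $m_f(Y\setminus V)Tm_f(V)=0$. Together with the hypothesis, this shows that $T$ commutes with $m_f(W)$ for $W$ open. The sets with this property form a $\sigma$-algebra.
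\end{proof}

\subsection{Proof of Theorem \ref{theo:criterion}}
\begin{proof}
We write $\pi'=\pi_{\nu'}$.

\emph{Step 1: $T$ does not move both coordinates.} Let $z\in L^2(\nu')$ vanish outside $C^-$ and put $v=T^*z$. Given $K$, take $S$ and $u$ as in (2). For $p\in P_n$ and $s\in S$,
\[
|\langle v,\pi(ps)u\rangle|=|\langle z,\pi'(ps)Tu\rangle|\le\|z\|\,\|m(s^{-1}p^{-1}C^-)Tu\| .
\]
Since $p^{-1}C^-\subset C^-$, the sets $s^{-1}p^{-1}C^-$, indexed by $P_n\times S$, have multiplicity at most $J^2$. Therefore
\[
\sum_{s\in S}\sum_{p\in P_n}|\langle v,\pi(p)\pi(s)u\rangle|^2\le J^2\|z\|^2\|T\|^2\|u\|^2 .
\]
Lemma \ref{lem:limit}, applied to each $a=\pi(s)u$, gives $K\int|v|^2\rho\,d\nu\le J^2\|z\|^2\|T\|^2$. As $K$ is arbitrary, $v$ vanishes on $E$. Thus $m(C^-)Tm(E)=0$, and by equivariance $m(\gamma C^-)Tm(\gamma E)=0$ for all $\gamma$.

Let $W_i\subset B_i$ be open, with complement $W_i^c$. If $\gamma D^+\subset W_1\times W_2$, then $\gamma C^-\supset W_1^c\times W_2^c$. Lemma \ref{lem:cover} yields
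\begin{equation}\label{eq:cross}
m(W_1^c\times W_2^c)\,T\,m(W_1\times W_2)=0 .
\end{equation}

\emph{Step 2: $T$ does not move a single coordinate.} Let
\[
T_0=m(B_1\times C_2^-)\,T\,m(B_1\times D_2^+).
\]
By \eqref{eq:cross} with $W_2=D_2^+$ and Lemma \ref{lem:borel}, $T_0$ commutes with $m(W\times B_2)$ for all Borel $W\subset B_1$. Let $z\in L^2(\nu')$ and let $\sigma$ be the marginal of $|z|^2\nu'$ on $B_1$.

Assume first that $\sigma\le c\nu_1$ for some constant $c$. Let $a=\one_{C^+}$ and $p\in P_n$. The function $\pi(p)a$ vanishes outside $pC_1^+\times D_2^+$, hence
\begin{align*}
|\langle T_0^*z,\pi(p)a\rangle|^2&=|\langle m(pC_1^+\times C_2^-)z,\pi'(p)Ta\rangle|^2\\
&\le c\,\nu_1(pC_1^+)\,\|m(B_1\times p^{-1}C_2^-)Ta\|^2 .
\end{align*}
By (3) the sum over $p\in P_n$ tends to $0$. By Lemma \ref{lem:limit}, $T_0^*z$ vanishes on $E$.

For general $z$, the space $B_1$ is covered up to a $\nu_1$-null set by countably many Borel sets $W$ on each of which $\sigma$ is at most a multiple of $\nu_1$. Applying the above to $m(W\times B_2)z$, we see again that $T_0^*z$ vanishes on $E$. Thus $m(B_1\times C_2^-)Tm(E)=0$. In the same way $m(C_1^-\times B_2)Tm(E)=0$.

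\emph{Step 3: conclusion.} Step 2 and equivariance give $m(B\setminus\gamma D^+)Tm(\gamma E)=0$ for all $\gamma$. By Lemma \ref{lem:cover}, $m(B\setminus W)Tm(W)=0$ for all open $W\subset B$, and Lemma \ref{lem:borel} proves the first assertion. If $\nu'=\nu$, it follows that $T$ is multiplication by a bounded function. This function is $\Gamma$-invariant, hence constant.
\end{proof}

\section{Harmonic measures in rank two}
We return to the setting of Subsection \ref{sub:statement} and assume \eqref{eq:gap}.

\subsection{Gromov products and random walks}
We write $\gamma$ for $\gamma o_i$ inside Gromov products. As $X_i$ is a proper $\mathrm{CAT}(-1)$ space, the Gromov product extends continuously to $\overline X_i=X_i\cup B_i$. There is a constant $\Delta$ such that for $x,y,z\in\overline X_i$
\begin{gather}
(x|z)_i\ge\min\{(x|y)_i,(y|z)_i\}-\Delta,\label{eq:hyp}\\
(\gamma^{-1}x|\gamma^{-1}y)_i=(x|y)_i+|\gamma|_i-(x|\gamma)_i-(y|\gamma)_i .\label{eq:base}
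\end{gather}
In particular
\begin{equation}\label{eq:move}
(\gamma x|\gamma)_i=|\gamma|_i-(x|\gamma^{-1})_i,\qquad(\gamma x|\gamma y)_i\ge(x|y)_i-|\gamma|_i .
\end{equation}
The set $\beta_i(x,r)=\{\eta\in B_i:(x|\eta)_i\ge r\}$ has diameter at most $e^{\Delta-r}$. The metric spaces $B_i$ are doubling. Since $\Gamma$ is discrete, there are constants $c_\Gamma,\alpha$ with
\begin{equation}\label{eq:growth}
\#\{\gamma\in\Gamma:|\gamma|_1+|\gamma|_2\le R\}\le c_\Gamma e^{\alpha R}\quad\forall R\ge0 .
\end{equation}

We use the following known facts. The measures $\nu_i$ have no atoms, and almost surely both $|w_n|_i/n$ and $(w_n|\xi_i)_i/n$ tend to $\ell_i>0$ \cite{MT}. Almost surely $-\frac1n\log\mu^n(w_n)\to h$ \cite{KV}. The absence of atoms implies
\begin{equation}\label{eq:small}
\lim_{r\to\infty}\ \sup_{x\in\overline X_i}\nu_i(\beta_i(x,r))=0 .
\end{equation}
The same facts hold for $\check\mu$, with the same $h$ and $\ell_i$, and $w_n^{-1}$ has law $\check\mu^n$.

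The measure $\nu$ satisfies $\nu=\sum_\gamma\mu^n(\gamma)\gamma_*\nu$, so it is quasi-invariant. It is ergodic: for an invariant set $W$, the martingale $(w_n)_*\nu(W)$ is constant and converges to $\one_W(\xi_1,\xi_2)$. Let
\[
\mathrm{Gr}=\sum_{n\ge0}\mu^n,\qquad\kappa(\gamma)=\Prob(\exists n\ge0:w_n=\gamma)=\mathrm{Gr}(\gamma)/\mathrm{Gr}(e).
\]
The strong Markov property gives $\nu\ge\kappa(\gamma)\gamma_*\nu$ and $\kappa(\gamma\gamma')\ge\kappa(\gamma)\kappa(\gamma')$.

\subsection{Counting typical elements}
Fix $\epsilon>0$, small in terms of $h,\ell_i,\delta_i,\alpha$, and put $a_i=(\delta_i-\epsilon)(\ell_i-10\epsilon)$. By \eqref{eq:gap} we may require
\begin{equation}\label{eq:eps}
10\epsilon<\min\{\ell_1,\ell_2\},\qquad h+\epsilon+14\alpha\epsilon<a_1+a_2 .
\end{equation}
Two further requirements on $\epsilon$, depending on the same constants only, appear in Proposition \ref{prop:pin} and Lemma \ref{lem:strips}.

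Let $A_n$ be the finite set of those $\gamma$ such that $\mu^n(\gamma)\ge e^{-n(h+\epsilon)}$ and, for $i=1,2$,
\[
\bigl||\gamma|_i-n\ell_i\bigr|\le\epsilon n,\qquad\nu_i\bigl(\beta_i(\gamma,n(\ell_i-10\epsilon))\bigr)\le e^{-na_i}.
\]
By the facts above, \eqref{eq:hyp} and the definition of $\delta_i$, almost surely we have, for all large $k$ and all $N\ge k$,
\begin{equation}\label{eq:typical}
w_k\in A_k,\qquad(w_k|\xi_i)_i\ge k(\ell_i-\epsilon),\qquad(w_k|w_N)_i\ge k(\ell_i-2\epsilon).
\end{equation}

\begin{lemma}\label{lem:count}(Typical elements with one prescribed coordinate.)
For $n$ large, for $i=1,2$ and for all $x\in\overline X_i$,
\[
\#\{\gamma\in A_n:(\gamma|x)_i\ge n(\ell_i-9\epsilon)\}\le2e^{n(h+\epsilon-a_i)} .
\]
\end{lemma}
\begin{proof}
Call this set $A'$ and suppose $\gamma_0\in A'$. Choose $r$ such that the supremum in \eqref{eq:small} is at most $1/2$. For $\gamma\in A'$, \eqref{eq:move} shows that $\gamma_*\nu_i$ gives mass at least $1/2$ to $\beta_i(\gamma,|\gamma|_i-r)$. For $n$ large, \eqref{eq:hyp} shows that this set is contained in $\beta=\beta_i(\gamma_0,n(\ell_i-10\epsilon))$. Hence
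\[
e^{-na_i}\ge\nu_i(\beta)\ge\sum_{\gamma\in A'}\mu^n(\gamma)\gamma_*\nu_i(\beta)\ge\tfrac12e^{-n(h+\epsilon)}\,\#A'.\qedhere
\]
\end{proof}

\subsection{Locating the walk in its sector}
Let $\Gamma_K$ be the set of those $\gamma$ for which there are $N\ge K$ and elements $\gamma_K,\dots,\gamma_N=\gamma$ with
\[
\gamma_k\in A_k,\qquad(\gamma_k|\gamma)_i\ge k(\ell_i-2\epsilon)\qquad(K\le k\le N,\ i=1,2).
\]
We say that $\gamma\in\Gamma_K$ is \emph{$(L,K,K')$-pinned} if no $g\in\Gamma$ satisfies
\begin{equation}\label{eq:slide}
|g|_1\le L,\qquad|g|_2\ge K',\qquad(g|\gamma)_2\ge|g|_2-L,\qquad g^{-1}\gamma\in\Gamma_K .
\end{equation}
In words, $\gamma$ ceases to be typical when the base point is pushed far towards $\gamma$ in the second factor alone.

\begin{prop}\label{prop:pin}(Most positions of the walk are pinned.)
For all $L,c>0$ there are $K,K'$ such that, for all large $N$, the element $w_N$ is $(L,K,K')$-pinned with probability at least $1-c$.
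\end{prop}
\begin{proof}
By \eqref{eq:typical} we can fix $K$ with $\Prob(w_N\in\Gamma_K)\ge1-c/2$ for all $N\ge K$. It suffices to show that almost surely there is $K'$ such that \eqref{eq:slide} has no solution for $\gamma=w_N$ with $N\ge K'$.

For $R$ large, the set
\[
Y=\{\eta\in B_2:\nu_2(\beta_2(\eta,k(\ell_2-10\epsilon)))\le e^{-ka_2}\text{ for all integers }k\ge R\}
\]
has positive $\nu_2$-measure. The points $\eta_k=w_k^{-1}\xi_2$ form an ergodic stationary sequence with law $\nu_2$, and $\eta_k$ is independent of $w_k$. Let $\Omega_k$ be the event that there are $g\in\Gamma$ and $y\in A_k$ with
\begin{gather}
|g|_1\le L,\qquad|w_k^{-1}g|_2\le7\epsilon k,\label{eq:o1}\\
(y|g^{-1}w_k)_1\ge k(\ell_1-9\epsilon),\label{eq:o2}\\
\eta_k\in Y\cap\beta_2\bigl(w_k^{-1}gy,\,k(\ell_2-9\epsilon)-\Delta\bigr).\label{eq:o3}
\end{gather}
Let $k$ be large and condition on $w_k$. By \eqref{eq:growth}, at most $c_\Gamma e^{\alpha(2L+14\epsilon k)}$ elements $g$ satisfy \eqref{eq:o1}. By Lemma \ref{lem:count}, for each of them at most $2e^{k(h+\epsilon-a_1)}$ elements $y$ satisfy \eqref{eq:o2}. The set in \eqref{eq:o3} is contained in $\beta_2(\eta,k(\ell_2-10\epsilon))$ for any of its points $\eta$, so its measure is at most $e^{-ka_2}$. By \eqref{eq:eps}, $\sum_k\Prob(\Omega_k)<\infty$. Almost surely only finitely many $\Omega_k$ occur.

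Fix a sample path with this property, satisfying \eqref{eq:typical}, and for which $\{k:\eta_k\in Y\}$ has a positive density. Let $K'$ be large, let $N\ge K'$, and suppose that $g$ satisfies \eqref{eq:slide} with $\gamma=w_N$. Let $\gamma_K,\dots,\gamma_{N'}=g^{-1}w_N$ be as in the definition of $\Gamma_K$. We have
\[
|\gamma_{N'}|_1\ge|w_N|_1-L,\qquad|\gamma_{N'}|_2\le|w_N|_2-|g|_2+2L,
\]
and therefore
\[
N'(\ell_1+\epsilon)\ge N(\ell_1-\epsilon)-L,\qquad|g|_2\le N(\ell_2+\epsilon)-N'(\ell_2-\epsilon)+2L .
\]
For $\epsilon$ small in terms of $\ell_1,\ell_2$, and $K'$ large, this gives $N'\ge N/2$ and $|g|_2\le N\ell_2/3$. The ratio of consecutive elements of $\{k:\eta_k\in Y\}$ tends to $1$. So there is $k$ with
\[
\eta_k\in Y,\qquad k\ell_2\le|g|_2\le k(\ell_2+\epsilon).
\]
Then $K'/(\ell_2+\epsilon)\le k\le N/3\le N'$. We check that $g$ and $y=\gamma_k$ witness $\Omega_k$, which is impossible for $K'$ large.

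By \eqref{eq:hyp} with middle point $w_N$, $(g|w_k)_2\ge k(\ell_2-2\epsilon)-\Delta$. Thus $|w_k^{-1}g|_2\le6\epsilon k+2\Delta$, which gives \eqref{eq:o1}. By \eqref{eq:move}, $(g^{-1}w_N|g^{-1}w_k)_1\ge k(\ell_1-2\epsilon)-L$. Also $(y|g^{-1}w_N)_1\ge k(\ell_1-2\epsilon)$, and \eqref{eq:o2} follows from \eqref{eq:hyp}. Finally, \eqref{eq:move} gives
\begin{align*}
(w_k^{-1}gy\,|\,w_k^{-1}w_N)_2&\ge(y|g^{-1}w_N)_2-7\epsilon k\ge k(\ell_2-9\epsilon),\\
(w_k^{-1}w_N\,|\,\eta_k)_2&\ge N(\ell_2-\epsilon)-k(\ell_2+\epsilon)\ge k\ell_2,
\end{align*}
and \eqref{eq:o3} follows from \eqref{eq:hyp}.
\end{proof}

\subsection{Shadows with bounded overlap}
Choose $x^+$ in the support of $\nu$ and $x^-$ in the support of $\check\nu$ with $x_i^+\ne x_i^-$ for $i=1,2$. This is possible because the marginals have no atoms. Fix $\Lambda>\max_i(x_i^+|x_i^-)_i+2\Delta$ and let
\[
D_i^\pm=\{\eta\in B_i:(\eta|x_i^\pm)_i>\Lambda-\Delta\}.
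\]
These sets are open, $D_i^+\cap D_i^-=\emptyset$, and $\nu(C^+)\ge\nu(D^+)>0$. Let $\Sigma$ be the set of those $\gamma$ with
\[
(\gamma|x_i^+)_i>\Lambda,\qquad(\gamma^{-1}|x_i^-)_i>\Lambda,\qquad|\gamma|_i>2\Lambda\qquad(i=1,2).
\]
If $\gamma\in\Sigma$ and $\eta\in C_i^+$, then $(\eta|\gamma^{-1})_i\le\Lambda$ by \eqref{eq:hyp}. Using \eqref{eq:move}, and arguing in the same way for $\gamma^{-1}$, we obtain
\begin{equation}\label{eq:shadow}
\gamma^{\pm1}C_i^\pm\subset\beta_i(\gamma^{\pm1},|\gamma|_i-\Lambda)\subset D_i^\pm .
\end{equation}
In particular the elements of $\Sigma$ are aligned.

Let $n=\lfloor N/2\rfloor$. Both $(w_N|w_n)_i$ and $(w_N^{-1}|w_N^{-1}w_n)_i$ tend to infinity in probability, and $w_n$ is independent of $w_N^{-1}w_n$. Hence, with $o=(o_1,o_2)$, the pair $(w_No,w_N^{-1}o)$ converges in law to $\nu\otimes\check\nu$. So there is $c_0>0$ with $\Prob(w_N\in\Sigma)\ge3c_0$ for all large $N$.

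Apply Proposition \ref{prop:pin} to $\mu$ and to $\check\mu$, with $L=1+2\Lambda+2\Delta$ and $c=c_0$. Let $\mathcal G$ be the set of those $\gamma\in\Sigma$ such that $\gamma$ is pinned for $\mu$ and $\gamma^{-1}$ is pinned for $\check\mu$, with the constants so obtained. Then
\begin{equation}\label{eq:good}
\Prob(w_N\in\mathcal G)\ge c_0\quad\text{for all large }N .
\end{equation}
For $j\in\mathbb N$ let $\mathcal G_j=\{\gamma\in\mathcal G:j\le|\gamma|_1<j+1\}$. Let $\check A_n$ be the analogue of $A_n$ for $\check\mu$. Each $\gamma\in\mathcal G_j$ satisfies
\begin{equation}\label{eq:times}
\gamma\in A_N,\quad\gamma^{-1}\in\check A_{N'}\quad\text{for some }N,N'\in\Bigl[\frac j{\ell_1+\epsilon},\frac{j+1}{\ell_1-\epsilon}\Bigr].
\end{equation}
Thus $\mathcal G_j$ is finite, and $|\gamma|_2\ge j(\ell_2-\epsilon)/(\ell_1+\epsilon)$ on $\mathcal G_j$.

\begin{lemma}\label{lem:overlap}(Bounded overlap.)
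There is $J$ such that, for all $j$, the families $(pC^+)_{p\in\mathcal G_j}$ and $(p^{-1}C^-)_{p\in\mathcal G_j}$ have multiplicity at most $J$.
\end{lemma}
\begin{proof}
Let $p,p'\in\mathcal G_j$ satisfy $pC^+\cap p'C^+\ne\emptyset$ and $|p'|_2\le|p|_2$. By \eqref{eq:shadow} and \eqref{eq:hyp},
\[
(p|p')_i\ge\min\{|p|_i,|p'|_i\}-\Lambda-\Delta .
\]
Hence $g=p^{-1}p'$ satisfies $|g|_1\le L$ and
\[
(g|p^{-1})_2=|g|_2-|p'|_2+(p|p')_2\ge|g|_2-L .
\]
Both $p^{-1}$ and $g^{-1}p^{-1}=(p')^{-1}$ are pinned for $\check\mu$. By the definition of pinned elements, $|g|_2$ is bounded by a constant. So $g$ lies in a finite set independent of $j$, and the first family has bounded multiplicity. For the second family, exchange the elements with their inverses and $\mu$ with $\check\mu$.
\end{proof}

\begin{lemma}\label{lem:strips}(Thin strips.)
For $\{i,i'\}=\{1,2\}$,
\[
\lim_{j\to\infty}\ \sup_{\eta\in B_{i'}}\ \sum_{p\in\mathcal G_j}\nu_i(pC_i^+)\,\one_{p^{-1}C_{i'}^-}(\eta)=0 .
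\]
\end{lemma}
\begin{proof}
Let $j$ be large, let $p\in\mathcal G_j$, and take $N,N'$ as in \eqref{eq:times}. By \eqref{eq:shadow} and the definition of $A_N$, we have $\nu_i(pC_i^+)\le e^{-Na_i}$. If $\eta\in p^{-1}C_{i'}^-$, then $(p^{-1}|\eta)_{i'}\ge N'(\ell_{i'}-9\epsilon)$. By Lemma \ref{lem:count} for $\check\mu$, this leaves at most $2e^{N'(h+\epsilon-a_{i'})}$ elements $p$ for each value of $N'$. The sum is therefore at most a constant times
\[
j\exp\Bigl(\frac j{\ell_1}\bigl(h-\delta_1\ell_1-\delta_2\ell_2+O(\epsilon)\bigr)\Bigr),
\]
where the constant in $O(\epsilon)$ depends only on $h,\ell_1,\ell_2,\delta_1,\delta_2$. For $\epsilon$ small this tends to $0$, by \eqref{eq:gap}.
\end{proof}

\subsection{Divergence of sums of square roots of the Poisson kernel}
Each of about $t$ scales contributes a positive amount to the integrals below. This is the phenomenon responsible for the polynomial factor in the Harish-Chandra function.

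\begin{prop}\label{prop:div}(Divergence.)
There is $c>0$ such that, for every large integer $t$, there are $j\in\mathbb N$, a set $S\subset\mathcal G_j$ and a function $u\ge0$ with $\|u\|^2\le t$, such that $\pi(s)u$ vanishes outside $C^+$ for all $s\in S$ and
\[
\sum_{s\in S}\langle\pi(s)u,\one\rangle^2\ge ct^2 .
\]
\end{prop}
\begin{proof}
Below, $c_1,c_2,\dots$ are positive constants independent of $t$. Let $M$ bound $|\cdot|_1$ and $|\cdot|_2$ on the support of $\mu$. Let $\mathcal H$ be the union of the sets $\mathcal G_j$ with $\ell_1t/2\le j\le2Mt$. There is $\theta\in\,]0,M]$, independent of $t$, with $|s|_i\ge\theta t$ for $s\in\mathcal H$ and $i=1,2$. Define
\[
k_t=\Bigl\lfloor\frac{\theta t}{2M}\Bigr\rfloor,\qquad\omega=\sum_{k=1}^{k_t}\mu^k,\qquad u_0=\Bigl(\sum_{r\in\Gamma}\omega(r)\,(\pi(r^{-1})\one)^2\Bigr)^{1/2}.
\]
Then $\|u_0\|^2=k_t\le t/2$, and $|r|_i\le\theta t/2$ whenever $\omega(r)>0$.

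\emph{Step 1: there are many straight factorizations.} Fix a large constant $\lambda$. A pair $(q,r)\in\Gamma^2$ is \emph{straight} if $\omega(r)>0$ and $(q^{-1}|r)_i\le\lambda$ for $i=1,2$. Let $t\le N\le2t$ and $1\le k\le k_t$. The elements $q=w_{N-k}$ and $r=q^{-1}w_N$ are independent, and $q^{-1}$ has law $\check\mu^{N-k}$ with $N-k\ge t/2$. The $\check\mu$-walk converges to the boundary, and \eqref{eq:small} holds for $\check\nu_i$. So for $\lambda$ large and then $t$ large, this pair is straight with probability at least $1-c_0/4$. By \eqref{eq:good}, $\Prob(w_N\in\mathcal H)\ge3c_0/4$ for $t$ large. Summing over $N$ and $k$ gives
\begin{equation}\label{eq:straight}
\sum_{\substack{(q,r)\text{ straight}\\ qr\in\mathcal H}}\mathrm{Gr}(q)\,\omega(r)\ge\frac{c_0}2\,t\,k_t\ge c_1t^2 .
\end{equation}

\emph{Step 2: the factorizations contribute on almost disjoint sets.} For a straight pair let
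\[
V(q,r)=\{\eta\in B:(\eta_i|q^{-1})_i\le\lambda\text{ and }(\eta_i|r)_i\le\lambda\text{ for }i=1,2\}.
\]
By \eqref{eq:small} we may assume $\nu(V(q,r))\ge1/2$. Let $s=qr$ and $\zeta\in r^{-1}V(q,r)$. By \eqref{eq:base},
\[
|r|_i-2\lambda\le(\zeta_i|s^{-1})_i\le|r|_i+\lambda,\qquad(r^{-1}|s^{-1})_i\ge|r|_i-\lambda .
\]
Suppose the same $\zeta$ arises from another straight factorization $s=q'r'$. Then $\bigl||r|_i-|r'|_i\bigr|\le3\lambda$, and \eqref{eq:hyp} gives $|r'r^{-1}|_i\le5\lambda+2\Delta$. By \eqref{eq:growth}, for fixed $s$ the sets $r^{-1}V(q,r)$ have multiplicity bounded by a constant. They are contained in
\[
U(s)=\{\zeta\in B:(\zeta_i|s^{-1})_i\le\theta t/2+\lambda\text{ for }i=1,2\}.
\]
Put
\[
I(s)=\kappa(s)^{1/2}\int_{U(s)}u_0\cdot\pi(s^{-1})\one\,d\nu .
\]
For a straight factorization $s=qr$ we have
\[
u_0\ge\omega(r)^{1/2}\pi(r^{-1})\one,\qquad\pi(s^{-1})\one\ge\kappa(q)^{1/2}\pi(r^{-1})\one,
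\]
and $\kappa(s)\ge\kappa(q)\kappa(r)\ge\kappa(q)\omega(r)/\mathrm{Gr}(e)$. The integral of $(\pi(r^{-1})\one)^2$ over $r^{-1}V(q,r)$ equals $\nu(V(q,r))\ge1/2$. Hence
\[
I(s)\ge c_2\sum_{\substack{(q,r)\text{ straight}\\ qr=s}}\mathrm{Gr}(q)\,\omega(r).
\]
By \eqref{eq:straight}, one of the at most $2Mt+1$ sets $\mathcal G_j$ forming $\mathcal H$ satisfies $\sum_{s\in\mathcal G_j}I(s)\ge c_3t$. We fix this $j$.

\emph{Step 3: arranging the supports.} Let $\tau=e^{-3\theta t/4}$. For each $i$ take a maximal $\tau$-separated subset of $B_i$, and a Borel partition of $B_i$ into cells indexed by this subset, each cell lying within distance $\tau$ of its index. Keep each cell of either partition independently with probability $1/2$. Let $Y_i$ be the union of the cells kept in $B_i$, and put
\[
u=u_0\one_{Y_1\times Y_2},\qquad S=\{s\in\mathcal G_j:s^{-1}D_i^-\cap Y_i=\emptyset\text{ for }i=1,2\}.
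\]
Then $\pi(s)u$ vanishes outside $C^+$ for all $s\in S$.

Let $s\in\mathcal G_j$ and $\zeta\in U(s)$. By \eqref{eq:shadow}, $s^{-1}D_i^-\subset\beta_i(s^{-1},\theta t-\Lambda)$. For $t$ large this set has diameter at most $\tau$, so by the doubling property it meets a bounded number of cells. By \eqref{eq:hyp} its distance to $\zeta_i$ is at least $e^{-\theta t/2-\lambda-\Delta}>2\tau$, so it does not meet the cell of $\zeta_i$. The event $\{s\in S,\ \zeta\in Y_1\times Y_2\}$ thus has probability at least $c_4$. Taking expectations, we find a choice of cells for which
\[
\sum_{s\in S}\kappa(s)^{1/2}\langle\pi(s)u,\one\rangle\ge c_4\sum_{s\in\mathcal G_j}I(s)\ge c_3c_4t .
\]
By Lemma \ref{lem:overlap} and \eqref{eq:mass}, $\kappa(S)\le J/\nu(C^+)$. The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}
\begin{proof}
We verify the hypotheses of Theorem \ref{theo:criterion}. With $\mathcal H$ as in the previous proof and $t$ large,
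\[
\mathrm{Gr}(e)\,\kappa(\mathcal H)\ge\sum_{N=t}^{2t}\Prob(w_N\in\mathcal H)\ge3c_0t/4 .
\]
Hence there are integers $j_n\to\infty$ with $\inf_n\kappa(\mathcal G_{j_n})>0$. Put $P_n=\mathcal G_{j_n}$. By \eqref{eq:shadow} and \eqref{eq:times}, the diameters of the sets $pC^+$, $p\in P_n$, tend to $0$ uniformly. Together with Lemma \ref{lem:overlap}, this gives condition (1). Condition (2) follows from Proposition \ref{prop:div} and Lemma \ref{lem:overlap}. Condition (3) is Lemma \ref{lem:strips}. Therefore $\pi_\nu$ is irreducible.

Let $\nu'$ be quasi-invariant. As $\nu$ is ergodic, either $\nu\ll\nu'$ or $\nu\perp\nu'$. In the first case, multiplication by $(d\nu/d\nu')^{1/2}$ embeds $\pi_\nu$ in $\pi_{\nu'}$. In the second case, take $W$ with $\nu(W)=1$ and $\nu'(W)=0$. Every intertwiner $T$ then satisfies $T=Tm(W)=m(W)T=0$.
\end{proof}

\subsection{Proofs of Corollary \ref{cor:lattice} and Corollary \ref{cor:free}}
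We use the following theorem of Hochman and Solomyak \cite{HS}. \emph{Consider a finitely supported probability measure on $\mathrm{SL}_2(\mathbb R)$ whose support consists of matrices with algebraic entries and generates an unbounded, totally irreducible group. Let $h$ be its asymptotic entropy and $\chi$ its Lyapunov exponent. Then its stationary measure on the projective line is exact dimensional, of dimension $\min\{1,h/(2\chi)\}$.} The number $2\chi$ is the drift in the hyperbolic plane of curvature $-1$.

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Both projections of $\Gamma$ are injective with dense image. By Margulis' arithmeticity theorem we may assume, after a conjugation, that they have algebraic entries. Lifting the projected walks to $\mathrm{SL}_2(\mathbb R)$ does not change $h$. The theorem, applied to $\mu$ and $\check\mu$, gives $\delta_i\ell_i=\min\{h,\ell_i\}$. We have $h>0$ because $\Gamma$ is not amenable. Hence $h<\ell_1+\ell_2$ implies \eqref{eq:gap}, and $\pi_\nu$ is irreducible.

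By \eqref{eq:typical}, $\nu$-almost every point lies, for all large $n$, in
\[
\bigcup_{\gamma\in A_n}\beta_1(\gamma,n(\ell_1-\epsilon))\times\beta_2(\gamma,n(\ell_2-\epsilon)).
\]
This set has Lebesgue measure $O(e^{n(h-\ell_1-\ell_2+3\epsilon)})$. Taking $\epsilon$ small shows that $\nu$ is singular, and the second part of Theorem \ref{theo:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
Let $X_i$ be the Cayley tree of $F_i$. The harmonic measure of a finitely supported generating walk on a free group is exact dimensional, and its dimension is the entropy divided by the drift \cite{Led}. Thus $\delta_i\ell_i=h(\mu_i)$, and Theorem \ref{theo:main} gives the first assertion.

In a fibre product over $Q$, the image of $w_n$ in $Q$ is a function of either coordinate. Denoting its law by $\mu_Q^n$, we get
\[
H(\mu^n)\le H(\mu_1^n)+H(\mu_2^n)-H(\mu_Q^n).
\]
If $Q$ is not amenable then $h(\mu_Q)>0$ \cite{KV}, so $h(\mu)<h(\mu_1)+h(\mu_2)$.
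\end{proof}

\begin{rema}\label{rem:examples}
The construction of Kaimanovich and Le Prince \cite{KL} gives simple random walks as in Corollary \ref{cor:lattice}. Let $S_0$ be a finite symmetric generating set, let $g\in\Gamma$ be loxodromic on $X_1$, and let $\mu$ be uniform on $S_0\cup\{g^{\pm N}\}$. Then $h\le\log(\#S_0+2)$. Furstenberg's formula reads
\[
\ell_1=\sum_\gamma\mu(\gamma)\int_{B_1}\bigl(|\gamma|_1-2(\gamma^{-1}|\eta)_1\bigr)\,d\nu_1(\eta).
\]
The sum of the integrands for $g^N$ and $g^{-N}$ is bounded below independently of $N$. It tends to infinity uniformly outside any neighborhood $U$ of the fixed points of $g$. Choose $U$ and $a\in\Gamma$ with $aU\cap U=\emptyset$. Then $\nu_1(aU)\ge\kappa(a)\nu_1(U)$, so $\nu_1(B_1\setminus U)$ is bounded below independently of $N$. Hence $\ell_1\to\infty$, and $h<\ell_1+\ell_2$ for $N$ large.
\end{rema}

\section{A reducible boundary representation}
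Here we use averages over finite subgroups to produce projections which commute with the whole group.

\begin{proof}[Proof of Proposition \ref{prop:lamp}]
Let $q=2k-1$. At each step the walker randomizes the lamp at its position, moves to a random neighbor in the Cayley tree of $F$, and randomizes the lamp there. By \cite{KW}, the Poisson boundary $(B,\nu)$ is the space of pairs formed by the final lamp configuration and the limit point $\xi\in\partial F$. Write $\pi=\pi_\nu$. Recall that the walker ever visits a given vertex at distance $d$ with probability $q^{-d}$.

For $x\in F$, let $e_x$ be the average of $\pi$ over the copy of $A$ at $x$. These projections commute with each other, with the lamp group, and with multiplication by functions of $\xi$. They define a joint spectral measure $\Pi$ on the space $\partial F\times\{0,1\}^F$ of pairs $(\xi,\chi)$, where $\chi(x)$ is the value of $e_x$. The measure $\Pi$ commutes with the lamp group and is $F$-equivariant. Let $\sigma=\langle\Pi(\cdot)\one,\one\rangle$. It suffices to find an $F$-invariant Borel set of $\sigma$-measure $1/2$.

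Let $Z(\xi,\chi)$ be the set of vertices $x$ such that $\chi=1$ on the ray $[x,\xi[$. Given the trajectory in the tree, the final lamps at the visited vertices are independent and uniform. Every vertex of $[e,\xi[$ is visited. So $e_x$ fixes the characteristic function of $\{x\in[e,\xi[\,\}$, and $e\in Z$ holds $\sigma$-almost surely.

We claim that $\sigma$-almost surely only finitely many $x\in Z$ satisfy $b_\xi(x)\ge0$, where $b_\xi(x)=|x|-2(x|\xi)$ is the Busemann function. Fix $0\le j\le t$ and $x$ with $|x|=j+t$. Let $O=\{(x|\xi)=j\}\subset B$. Let $x_1,\dots,x_t=x$ be the last $t$ vertices of $[e,x]$, and put $\bar e=e_{x_1}\cdots e_{x_t}$. Partition $O$ into $O_0,\dots,O_t$ according to the largest $i$ such that the lamp at $x_i$ is non-trivial, with $i=0$ if there is none.

On $O_i$, $i\ge1$, the walker reaches $x_i$ and later returns to the ray. Hence $\nu(O_i)\le q^{-j-2i}$, and this also holds for $i=0$. The translates of $O_i$ by the $|A|^{t-i}$ configurations on $x_{i+1},\dots,x_t$ are disjoint. With $Q=\min\{|A|,q^2\}>q$ we obtain
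\[
\|\bar e\,\one_{O_i}\|^2\le|A|^{i-t}\nu(O_i)\le q^{-j}Q^{-t},\qquad\|\bar e\,\one_O\|^2\le(t+1)^2q^{-j}Q^{-t}.
\]
There are at most $2q^{j+t}$ choices for $x$. So the $\sigma$-expectation of the number of $x\in Z$ with $b_\xi(x)\ge0$ is at most $2\sum_t(t+1)^3(q/Q)^t<\infty$. This proves the claim.

Translations change Busemann functions by additive constants. Therefore, on an invariant $\sigma$-conull Borel set, $b_\xi$ attains its maximum over $Z$ on a finite non-empty set $Z_{\max}$, which depends equivariantly on $(\xi,\chi)$. Let $\Phi(\xi,\chi)$ be the lexicographically least point of $\{x^{-1}\xi:x\in Z_{\max}\}$. The map $\Phi$ is Borel and $F$-invariant. Its value lies in the countable orbit $F\xi$, and the law of $\xi$ has no atoms, so $\Phi_*\sigma$ has no atoms. The preimage of a set of $\Phi_*\sigma$-measure $1/2$ is the required invariant set.
\end{proof}

\end{document}
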